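\documentclass[12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tikz-cd}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\sign}{\operatorname{sign}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\begin{document}

\title{Riemannian Foliations Of Spheres With Exotic Leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

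\begin{abstract}
We show that the standard $15$-sphere is a smooth fibre bundle over $\Sph^8$ whose fibre is an exotic $7$-sphere. This answers a question of Lytchak and Wilking.
\end{abstract}
\maketitle

\section{Introduction}

Very few manifolds occur as leaves of Riemannian foliations of spheres. Results of Browder \cite{Bro63} and Ghys \cite{Ghy84}, among others, left a short list of candidates, which Lytchak and Wilking reduced to the following.

\begin{thm}[\cite{LW16}]\label{T:LW}
Let $\mathcal F$ be a Riemannian foliation, with leaves of dimension $0<k<n$, of a Riemannian manifold $M$ homeomorphic to $\Sph^n$. Then $k\in\{1,3,7\}$, and moreover:
\begin{enumerate}[(i)]
\item If $k=3$, the generic leaf is diffeomorphic to $\Sph^3$ or $\RP^3$.
\item If $k=7$, then $n=15$ and the leaves are the fibres of a Riemannian submersion $M\to B$. The base is homeomorphic to $\Sph^8$ and the leaves are homeomorphic to $\Sph^7$.
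\end{enumerate}
\end{thm}

The three manifolds in (ii) are only determined up to homeomorphism. If $M$ is round, the submersion is the Hopf fibration \cite{Wil01}. In general $M$ can be exotic \cite{Shi57}, and so can $B$, as one sees by pulling back the Hopf fibration along a map of degree one. At the end of \cite{LW16}, Lytchak and Wilking raise the remaining question: \emph{can the leaves be exotic spheres?} To our knowledge, this has not been decided for any exotic $7$-sphere.

In this paper we show that they can. Recall that oriented homotopy $7$-spheres form a cyclic group $\Theta_7$ of order $28$ \cite{KM63}. A bundle over $\Sph^8$ with fibre $\Sigma\in\Theta_7$ has an \emph{Euler number}, given by the boundary map $\pi_8(\Sph^8)\to\pi_7(\Sigma)$, and its total space is a homotopy sphere exactly when this number is $\pm1$. Every smooth bundle is a Riemannian submersion for suitable metrics, so the question is which Euler numbers occur.

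\begin{mainthm}\label{MT:leaves}
Let $\Sigma$ be a homotopy $7$-sphere.
\begin{enumerate}
\item If $\Sigma$ has order $7$ in $\Theta_7$, there is a smooth $\Sigma$-bundle over $\Sph^8$ with Euler number $1$. In particular, some homotopy $15$-sphere has a Riemannian foliation all of whose leaves are diffeomorphic to $\Sigma$.
\item In general, there is a smooth $\Sigma$-bundle over $\Sph^8$ whose Euler number is a power of $2$.
\end{enumerate}
\end{mainthm}

Thus six of the $27$ oriented exotic $7$-spheres are leaves. We do not decide whether those of even order are leaves as well; by (2), any obstruction is $2$-primary.

Exotic leaves do not force the total space or the base to be exotic:

\begin{mainthm}\label{MT:standard}
Let $\Sigma\in\Theta_7$ have order $7$. Let $M$ be the standard sphere $\Sph^{15}$ or, more generally, the total space of a linear $\Sph^7$-bundle over $\Sph^8$ with Euler number $1$. Then there are infinitely many smooth bundles
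\[
\Sigma\longrightarrow M\longrightarrow \Sph^8,
\]
no two of which are related by a homeomorphism of $M$ taking fibres to fibres.
\end{mainthm}

These bundles cannot have a compact structure group. The orbit map of such a group would be non-zero on $\pi_7$, hence onto $\Sigma$, and a homogeneous homotopy sphere is standard \cite{Bre61}. By \cite{Her60}, their fibres are therefore not totally geodesic for any submersion metric.

Our starting point is the classification of Riemannian foliations on homotopy CROSSes by Radeschi, Scoffone and Wiemeler \cite{RSW26}. They treat $7$-dimensional leaves that carry a free circle action by passing to the quotient, a homotopy $\CP^3$, whose first Pontryagin class gives an obstruction. We use the same device to prove existence. We divide $\Sigma$ by the action of a $2$-torus, and show that the obstruction to building the bundle vanishes at the prime $7$ unless the first Pontryagin class of the homotopy quotient divides the Euler class. The other primes are handled by pulling back linear bundles and changing their smooth structure.

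The description of $\Diff(\Sigma)$ through its action on frames is classical, see \cite{ABK72}, \cite{BL74}, and so is the smoothing theory that we use. The idea of probing classifying spaces with non-linear actions on spheres also appears in the work of Galatius and Randal-Williams on $B\Top(d)$ \cite{GRW23}.

\section{$\Sigma$ with a torus action}\label{S:torus}

Fix $\Sigma\in\Theta_7$, let $G=\Diff^+(\Sigma)$, and put
\[
A(\Sigma)=\pi_8(BG)=\pi_7(G).
\]
By clutching, each $a\in A(\Sigma)$ determines a smooth bundle $\Sigma\to E_a\to\Sph^8$. Its Euler number $e(a)$ is the image of $a$ under the map $\pi_7(G)\to\pi_7(\Sigma)=\Z$ given by evaluation at a point. In particular, $e:A(\Sigma)\to\Z$ is a homomorphism.

If a group $K$ acts on a space $Y$, we write $Y_K=EK\times_KY$ for the homotopy quotient. Let $F\to\Sigma$ be the bundle of oriented frames. The group $G$ acts transitively on $F$, and the orbit map is a fibration. The stabilizer of a frame is weakly equivalent to the group of diffeomorphisms that fix a disc pointwise. The complement of an open disc in $\Sigma$ is diffeomorphic to $D^7$ by the $h$-cobordism theorem, so $F_G\simeq B\Diff_\partial(D^7)$. Morlet's theorem (\cite{BL74}, \cite[Essay V]{KS77}) identifies this space with a component of a sevenfold loop space:
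\begin{equation}\label{E:Morlet}
F_G\simeq B\Diff_\partial(D^7)\simeq\Omega^7_0Q,\qquad Q:=\Top(7)/\Or(7).
\end{equation}
The fibration $F\to F_G\to BG$ gives an exact sequence
\begin{equation}\label{E:exact}
\pi_7(G)\longrightarrow\pi_7(F)\longrightarrow\pi_7(F_G).
\end{equation}
We call the image of $\gamma\in\pi_7(F)$ in $\pi_7(\Sigma)=\Z$ the \emph{degree} of $\gamma$. By \eqref{E:exact}, the Euler numbers of $\Sigma$-bundles are the degrees of the classes that vanish in $\pi_7(F_G)$. We will not need to know this last group.

Suppose now that a torus $T$ acts smoothly on $\Sigma$. The homomorphism $T\to G$ gives a diagram of fibrations
\begin{center}
\begin{tikzcd}
\Sigma\arrow[d]& F\arrow[l]\arrow[r,equal]\arrow[d,"j"]& F\arrow[d]\\
\Sigma_T\arrow[d]& F_T\arrow[l]\arrow[r,"\kappa"]\arrow[d]& F_G\arrow[d]\\
BT& BT\arrow[l,equal]\arrow[r]& BG
\end{tikzcd}
\end{center}
Let $e_T\in H^8(BT;\Z)$ be the Euler class of the spherical fibration on the left. Let
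\[
p_T\in H^4(\Sigma_T;\Z)=H^4(BT;\Z)
\]
be the first Pontryagin class of its vertical tangent bundle $(T\Sigma)_T$.

\begin{lem}\label{L:criterion}
Suppose that, in the polynomial ring $H^*(BT;\FF_7)$, the class $p_T$ is non-zero and does not divide $e_T$. Then there is $a\in A(\Sigma)$ with $e(a)$ prime to $7$.
\end{lem}

\begin{proof}
Let $R=\Z_{(7)}$. Multiplication by $p_T$ is a map $H^4(BT;R)\to H^8(BT;R)$ of finitely generated free $R$-modules which is injective modulo $7$. Its cokernel is therefore free, and by assumption the image of $e_T$ in the cokernel is not divisible by $7$. Hence there is $z\in H_8(BT;R)$ with
\begin{equation}\label{E:z}
\langle e_T,z\rangle=1,\qquad \langle y\,p_T,z\rangle=0\quad\text{for all }y\in H^4(BT;R).
\end{equation}

We first use $z$ to find a class in $\pi_7(F)$ that vanishes in the homology of $F_T$. Since $\pi_6(\SO(7))=0$, we have $F\simeq\Sph^7\times\SO(7)$. Thus $H_t(F;R)$ is $R$ for $t=0,3$, is $R^2$ for $t=7$, and is zero for all other $t\leq7$. At the prime $7$, the group $\mathrm{Spin}(7)$ is equivalent to $\Sph^3\times\Sph^7\times\Sph^{11}$ \cite{Ser53}. So the Hurewicz map $\pi_7(F)\otimes R\to H_7(F;R)$ is onto.

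Consider the Serre spectral sequences of $F\to F_T\to BT$ with coefficients in $R$. In cohomology, the image of $d_4:H^3(F;R)\to H^4(BT;R)$ is the kernel of $H^4(BT;R)\to H^4(F_T;R)$. This kernel contains $p_T$, because $(T\Sigma)_T$ becomes trivial on its own frame bundle $F_T$. As $p_T$ is not divisible by $7$, there is a generator $x$ of $H^3(F;R)$ with $d_4x=p_T$. Then $d_4(y\otimes x)=y\,p_T$ for all $y\in H^4(BT;R)$.

By \eqref{E:z}, the dual differential
\[
d^4:H_8(BT;R)\longrightarrow H_4(BT;R)\otimes H_3(F;R)
\]
vanishes on $z$. The differentials $d^i$ with $i=2,3,5,6,7$ send $z$ into rows which are zero. Hence $z$ survives to the eighth page. Let $w\in H_7(F;R)$ represent $d^8z$, so that $j_*w=0$ in $H_7(F_T;R)$. Comparing with the spectral sequence of $\Sigma_T\to BT$, we see that $w$ projects to $\pm\langle e_T,z\rangle[\Sigma]=\pm[\Sigma]$.

After multiplying $w$ by a suitable integer prime to $7$, we obtain a class $\gamma\in\pi_7(F)$ of degree prime to $7$ such that $j_*\gamma$ has trivial Hurewicz image in $H_7(F_T;\Z)$.

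We now pass from homology to homotopy. By the Atiyah--Hirzebruch spectral sequence, the kernel of the stable Hurewicz map $\pi_7^s(F_T)\to \widetilde H_7(F_T;\Z)$ is filtered by subquotients of the groups $\widetilde H_{7-t}(F_T;\pi_t^s)$, $1\leq t\leq6$. These stable stems have orders $2,2,24,1,1,2$, so the kernel is killed by $192$. We replace $\gamma$ by $192\gamma$. The degree is still prime to $7$, and $j\circ\gamma$ is now stably null-homotopic. The space $\Sph^7\wedge F_T$ is $7$-connected, so by Freudenthal's theorem the sevenfold suspension
\[
\mathrm{id}\wedge(j\circ\gamma):\Sph^{14}\longrightarrow\Sph^7\wedge F_T
\]
is already null-homotopic.

By \eqref{E:Morlet}, the map $\kappa$ has an adjoint $\hat\kappa:\Sph^7\wedge F_T\to Q$. The adjoint of $\kappa\circ j\circ\gamma$ is the composition of $\hat\kappa$ with the suspension above, hence it is null-homotopic. So $\gamma$ vanishes in $\pi_7(F_G)$, and by \eqref{E:exact} its degree is an Euler number.
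\end{proof}

\begin{rmk*}
For a free circle action, $\Sigma_T$ is a homotopy $\CP^3$. The congruence used in \cite[Section 2.2]{RSW26} says that $p_T$ is then $4$ modulo $24$. In particular $p_T\neq0$, and \eqref{E:z} has no solution. This is why we use a torus of rank two.
\end{rmk*}

\section{$\Sigma$ a Brieskorn sphere}\label{S:Brieskorn}

For $k\geq1$, put $c=6k-1$ and
\[
f(z)=2z_0z_1+z_2^2+z_3^3+z_4^{c},\qquad \Sigma_k=f^{-1}(0)\cap\Sph^9\subset\C^5.
\]
A unitary change of coordinates turns $2z_0z_1$ into $z_0^2+z_1^2$. By Brieskorn's theorem \cite{Bri66}, $\Sigma_k$ is a homotopy sphere, $\Sigma_1$ generates $\Theta_7$, and $\Sigma_k=k\Sigma_1$.

\begin{lem}\label{L:prime7}
If the order of $\Sigma\in\Theta_7$ is divisible by $7$, there is $a\in A(\Sigma)$ with $e(a)$ prime to $7$.
\end{lem}

\begin{proof}
We have $\Sigma=\Sigma_k$ for some $k$ not divisible by $7$. Reversing the orientation of $\Sigma$ replaces $k$ by $-k$ modulo $28$ and does not affect the claim. We may thus assume that $k\equiv1,2,3$ or $4$ modulo $7$, that is,
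\begin{equation}\label{E:c}
c\not\equiv0,\pm1\pmod 7.
\end{equation}

Let $T=\Sph^1\times\Sph^1$, and identify its characters with the linear forms in $H^*(BT;\Z)=\Z[u,v]$. Let $T$ act on the coordinates of $\C^5$ with weights
\[
w_0=3cv+u,\quad w_1=3cv-u,\quad w_2=3cv,\quad w_3=2cv,\quad w_4=6v.
\]
Then $f$ is equivariant of weight $6cv$, so $T$ acts on $\Sigma$. We check the assumptions of Lemma \ref{L:criterion}.

Zero is a regular value of $f|_{\Sph^9}$. Hence there is an equivariant isomorphism $T\Sigma\oplus\R\oplus\C\cong\Sigma\times\C^5$, where $T$ acts trivially on $\R$ and with weight $6cv$ on $\C$. This gives
\[
p_T=\sum_{i=0}^4w_i^2-(6cv)^2=2u^2+(36-5c^2)v^2,
\]
which is non-zero modulo $7$.

To compute $e_T$, consider the Gysin map of the inclusion $i:\Sigma\to\Sph^9$,
\[
i_!:H^*(\Sigma_T;\Z)\longrightarrow H^{*+2}(\Sph^9_T;\Z),\qquad H^*(\Sph^9_T;\Z)=\Z[u,v]/(w_0w_1w_2w_3w_4).
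\]
It is $\Z[u,v]$-linear, and $i_!(1)=\pm6cv$ because $\Sigma$ is the transverse zero set of $f$. Since $e_T$ vanishes in $H^*(\Sigma_T;\Z)$, we get $6cv\,e_T=n\,w_0w_1w_2w_3w_4$ for some $n\in\Z$. Therefore
\[
e_T=6nc\,v^2(9c^2v^2-u^2).
\]
The subgroup $C$ of order $7$ in the second factor of $T$ has weights $3c,3c,3c,2c,6$, so by \eqref{E:c} it acts freely on $\Sigma$. If $7$ divided $n$, the Gysin sequence of $\Sigma_C\to BC$ would embed the infinite-dimensional ring $H^*(BC;\FF_7)$ into the cohomology of the closed manifold $\Sigma/C$. Hence $n$ is prime to $7$.

In $\FF_7[u,v]/(p_T)$ we have $2u^2=(5c^2-36)v^2$, and so
\[
e_T=3nc\,(13c^2+36)\,v^4=3nc\,(1-c^2)\,v^4.
\]
The coefficient is non-zero by \eqref{E:c}. Moreover $p_T$ does not divide $v^4$, since it contains the term $2u^2$. Thus $p_T$ does not divide $e_T$, and Lemma \ref{L:criterion} applies.
\end{proof}

\section{Pullbacks of linear bundles}\label{S:pullback}

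In this section we treat the primes that do not divide the order of $\Sigma$, and prove Theorem \ref{MT:leaves}.

We regard $B\SO(7)\to B\STop(7)$ as a fibration with fibre $Q$. Given an oriented topological $\Sph^7$-bundle $E\to\Sph^8$, let $\tau$ classify its vertical tangent microbundle. By a \emph{lift} we mean a dashed arrow in the diagram
\begin{center}
\begin{tikzcd}
& B\SO(7)\arrow[d]\\
E\arrow[r,"\tau"']\arrow[ur,dashed]& B\STop(7)
\end{tikzcd}
\end{center}
and homotopies of lifts are understood to cover $\tau$. We use the following facts from smoothing theory (\cite[Essays IV and V]{KS77}, \cite{BL74}).
\begin{itemize}
\item Up to homotopy, every lift comes from a structure of smooth fibre bundle on $E\to\Sph^8$. The restriction of the lift to a fibre determines the smooth structure of that fibre up to isotopy.
\item The space $Q$ is simply connected, and $\pi_7(Q)\to\pi_7(\Top/\Or)=\Theta_7$ is an isomorphism. It sends the difference between the lift of a smooth structure on $\Sph^7$ and the standard lift to the class of that structure.
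\item Two smooth structures on a closed manifold $N$ of dimension at least $5$ differ by an element of the abelian group $[N,\Top/\Or]$. This element is the difference of the two lifts to $B\Or$ of the stable tangent microbundle.
\end{itemize}
For $h\in\pi_8(B\SO(8))$, we write $E_h$ for the associated linear $\Sph^7$-bundle and $e(h)$ for its Euler number.

\begin{lem}\label{L:pullback}
Let $\Sigma\in\Theta_7$ have order $r$, and let $h\in\pi_8(B\SO(8))$. Then there are $i\geq0$ and $b\in A(\Sigma)$ such that $E_b$ is isomorphic to $E_{r^ih}$ as an oriented topological bundle. Furthermore, the two smooth structures on the total space differ by an element of $[E_b,\Top/\Or]$ that is killed by a power of $r$.
\end{lem}

\begin{proof}
Let $E=E_h$. Let $\Gamma\to\Sph^8$ be the fibration whose fibre $\Gamma_x$ is the space of lifts of the restriction of $\tau$ to the fibre of $E$ over $x$. For any map $g:\Sph^8\to\Sph^8$, the maps $\Sph^8\to\Gamma$ covering $g$ are the lifts for the bundle $g^*E$. Define $\Gamma'\to\Sph^8$ in the same way from the localized fibration
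\[
Q[1/r]\longrightarrow B\SO(7)[1/r]\longrightarrow B\STop(7)[1/r].
\]
Localization gives a map $\ell:\Gamma\to\Gamma'$ over $\Sph^8$. The linear structure of $E$ gives a section of $\Gamma$, and we denote its image in $\Gamma'$ by $s$.

Fix $x\in\Sph^8$ and an orientation preserving homeomorphism from the fibre of $E$ over $x$ to $\Sigma$. This determines a point $\lambda\in\Gamma_x$, which differs from the linear lift by an element of order $r$ in $\pi_7(Q)$. Hence $\ell(\lambda)$ and $s(x)$ lie in the same component of $\Gamma'_x$. After deforming $s$ through sections, we may assume that they are equal. We use $\lambda$ and $\ell(\lambda)$ as base points.

Evaluation at a point of $\Sph^7$ gives a fibration $\Omega^7Q\to\Gamma_x\to Q$, and similarly for $\Gamma'_x$. By the five lemma, $\pi_t(\Gamma_x)\to\pi_t(\Gamma'_x)$ becomes an isomorphism after inverting $r$, for all $t\geq2$. By the five lemma again, the same holds for $\ell_*:\pi_8(\Gamma)\to\pi_8(\Gamma')$. So there are $i\geq0$ and a based map $\mu:\Sph^8\to\Gamma$ with
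\[
\ell_*[\mu]=r^i[s].
\]

The map $\mu$ covers a map $g$ of degree $r^i$. It is thus a lift for $g^*E\cong E_{r^ih}$, and it restricts to $\lambda$ on one fibre. The corresponding smooth bundle has fibre $\Sigma$, so it is $E_b$ for some $b\in A(\Sigma)$.

Finally, $\ell\circ\mu$ and $s\circ g$ are two sections of $g^*\Gamma'$. Their difference lies in $\pi_8(\Gamma'_x)$ and maps to zero in $\pi_8(\Gamma')$. Since $\Gamma'$ has a section, $\pi_8(\Gamma'_x)\to\pi_8(\Gamma')$ is injective, and the difference is zero. In other words, the new lift and the linear lift become homotopic after inverting $r$. The tangent bundle of the total space is the sum of the vertical bundle and the pullback of $T\Sph^8$. So the difference of the two smooth structures vanishes in $[E_b,\Top/\Or]\otimes\Z[1/r]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:leaves}]
Let $r$ be the order of $\Sigma$, and write $e(A(\Sigma))=m\Z$ with $m\geq0$. Applying Lemma \ref{L:pullback} to the Hopf bundle shows that $m$ divides a power of $r$. If $7$ divides $r$, then $m$ is prime to $7$ by Lemma \ref{L:prime7}. Since $r$ divides $28$, the number $m$ is a power of $2$ in all cases, and $m=1$ if $r=7$.
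\end{proof}

\section{Foliations on the standard $\Sph^{15}$}\label{S:standard}

It remains to prove Theorem \ref{MT:standard}. From now on $\Sigma$ has order $7$. The group $\Theta_{15}$ has order $16256=2^7\cdot127$ \cite{KM63}, so it is enough to identify the total space after inverting $7$.

For $a\in A(\Sigma)$, let $D_a$ be the mapping cylinder of $E_a\to\Sph^8$. Since $\Sigma$ is homeomorphic to $\Sph^7$, this is a topological $8$-disc bundle over $\Sph^8$, and its boundary is the smooth manifold $E_a$. We fix the orientation convention so that the zero section has self-intersection number $e(a)$. Define $q(a)\in\Q$ in terms of the rational Pontryagin class of $D_a$ by
\[
p_2(D_a)=6\,q(a)\,\iota,
\]
where $\iota$ is the generator of $H^8(D_a;\Z)=H^8(\Sph^8;\Z)$. This class is pulled back along $\Sph^8\to BG\to B\Top(8)$, where the second map is given by coning. Hence $q:A(\Sigma)\to\Q$ is a homomorphism. We define $D_h$ and $q(h)$ in the same way for linear bundles. For these, $(e(h),q(h))$ runs through all pairs of integers of equal parity \cite{Shi57}.

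We will use the following consequence of Wall's classification \cite{Wal62}. Let $P\in\Theta_{15}$ be the boundary of the $E_8$-plumbing. If $W$ is a compact, oriented, $7$-connected smooth $16$-manifold bounded by a homotopy sphere, and $p_2(W)=6\chi$, then $\sign W-\chi^2$ is divisible by $8$ and
\begin{equation}\label{E:Wall}
\partial W=\frac{\sign W-\chi^2}{8}\,P\qquad\text{in }\Theta_{15}.
\end{equation}
In particular, a linear bundle $h$ with $e(h)=1$ has
\begin{equation}\label{E:linear}
E_h=\frac{1-q(h)^2}{8}\,P.
\end{equation}

We cannot apply \eqref{E:Wall} to $D_a$, which is only a topological manifold, so we first replace it by a smooth one. Let $B_{\Or}$ and $B_{\Top}$ be the $7$-connected covers of $B\Or$ and $B\Top$. Let $MB_{\Or}$ and $MB_{\Top}$ be their Thom spectra, and put
\[
\mathcal R=\pi_{16}(MB_{\Top},MB_{\Or}).
\]
This group is finite, because the homotopy groups of $\Top/\Or$ are finite. By topological transversality \cite[Essay III]{KS77}, it is the bordism group of compact topological $16$-manifolds with a normal $B_{\Top}$-structure, whose boundary is smooth and has a compatible normal $B_{\Or}$-structure.

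On oriented $6$-connected manifolds these structures exist and are unique, since $\pi_7(B\Or)=\pi_7(B\Top)=0$. We thus obtain a map
\[
\Phi:A(\Sigma)\longrightarrow\mathcal R,\qquad\Phi(a)=[D_a,E_a].
\]
It is a homomorphism. Indeed, the bundles given by $a$, $a'$ and $a+a'$ form the boundary of a smooth $\Sigma$-bundle over $\Sph^9$ with three open discs removed. Its total space and its mapping cylinder are $6$-connected, and they provide the required bordism. Let
\[
A'=\{a\in A(\Sigma)\mid \Phi(a)\text{ is killed by a power of }7\}.
\]
This is a subgroup of $A(\Sigma)$, of finite index prime to $7$.

\begin{lem}\label{L:inA}
For every $h\in\pi_8(B\SO(8))$, the element $b$ of Lemma \ref{L:pullback} lies in $A'$.
\end{lem}

\begin{proof}
Let $B'\to B_{\Top}$ be the pullback of the fibration $B_{\Or}[1/7]\to B_{\Top}[1/7]$. The natural map $B_{\Or}\to B'$ is an isomorphism on homotopy groups after inverting $7$, hence also on homology with coefficients in $\Z[1/7]$. Therefore
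\[
\mathcal R\longrightarrow\pi_{16}(MB_{\Top},MB')
\]
is an isomorphism after inverting $7$.

The pairs $(D_b,E_b)$ and $(D_{r^ih},E_{r^ih})$, where $r=7$, have the same underlying topological manifold. They differ only in the lift to $B_{\Or}$ along the boundary. The fibre of $B_{\Or}\to B_{\Top}$ is the $6$-connected cover of $\Top/\Or$, and $E_b$ is $6$-connected. So the difference of these lifts is, up to sign, the element of $[E_b,\Top/\Or]$ in Lemma \ref{L:pullback}, and the lifts become homotopic in $B'$. Hence the two pairs define the same element of $\mathcal R\otimes\Z[1/7]$. The linear pair defines zero, because its disc bundle is smooth.
\end{proof}

\begin{lem}\label{L:total}
Let $a\in A'$ satisfy $e(a)=1$. Then, for all large $j$,
\[
7^jE_a=\frac{7^j\,(1-q(a)^2)}{8}\,P\qquad\text{in }\Theta_{15}.
\]
\end{lem}

\begin{proof}
Take any $j$ with $7^j\Phi(a)=0$, and let $D$ be the disjoint union of $7^j$ copies of $D_a$. There is then a compact smooth $B_{\Or}$-manifold $W$ with $\partial W=\partial D$ such that the closed topological manifold $Z=D\cup(-W)$ is an oriented boundary. By surgery in the interior of $W$, below the middle dimension, we may assume that $W$ is $7$-connected. This changes $Z$ by a bordism.

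The signature and the rational Pontryagin number $p_2^2$ of $Z$ vanish. Since $\partial D$ is a union of homotopy spheres, the intersection form of $Z$ is the orthogonal sum of those of $D$ and $-W$. Writing $p_2(W)=6\chi$, we obtain
\[
\sign W=7^j,\qquad\chi^2=7^jq(a)^2.
\]
Now join the boundary components of $W$ by $7^j-1$ disjoint arcs, and remove tubular neighbourhoods of these arcs. The result is $7$-connected and has the same intersection form and the same class $\chi$. Its boundary is the connected sum of $7^j$ copies of $E_a$, so the claim follows from \eqref{E:Wall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:standard}]
Write $M=E_h$ with $e(h)=1$, and put $L=8\cdot16256$. We first claim that if
\begin{equation}\label{E:good}
a\in A',\qquad e(a)=1,\qquad q(a)-q(h)\in L\,\Z[1/7],
\end{equation}
then $E_a$ is diffeomorphic to $M$. Indeed, $q(h)$ is an integer, so $q(a)^2-q(h)^2\in L\,\Z[1/7]$. For large $j$, the number $7^j(q(a)^2-q(h)^2)/8$ is thus an integer multiple of $|\Theta_{15}|$. By \eqref{E:linear} and Lemma \ref{L:total}, $7^jE_a=7^jE_h$. Since $|\Theta_{15}|$ is prime to $7$, the claim follows.

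Next we construct an element satisfying \eqref{E:good}. By Lemma \ref{L:prime7}, there is $a_0\in A(\Sigma)$ with $e(a_0)$ prime to $7$. After multiplying $a_0$ by a suitable integer prime to $7$, we may assume in addition that
\[
a_0\in A',\qquad e(a_0)\in L\,\Z,\qquad q(a_0)\in L\,\Z[1/7].
\]
By Lemmas \ref{L:pullback} and \ref{L:inA}, there is $b\in A'$ with $e(b)=7^i$ and $q(b)=7^iq(h)$. Choose integers $x,y$ with $7^ix+e(a_0)y=1$, and let $a=xb+ya_0$. Then $a\in A'$, $e(a)=1$, and
\[
q(a)-q(h)=y\bigl(q(a_0)-e(a_0)q(h)\bigr)\in L\,\Z[1/7].
\]
So $M$ is the total space of a smooth $\Sigma$-bundle over $\Sph^8$.

To get infinitely many such bundles, apply Lemmas \ref{L:pullback} and \ref{L:inA} to a linear bundle with $e=0$ and $q=2$. This gives $b'\in A'$ such that $e(b')=0$ and $q(b')$ is a non-zero integer. All the elements $a_t=a+tLb'$, $t\in\Z$, satisfy \eqref{E:good}, and $|q(a_t)|$ takes infinitely many values. A homeomorphism of total spaces that takes fibres to fibres extends to a homeomorphism of the mapping cylinders. It therefore preserves $|q|$, by the topological invariance of rational Pontryagin classes.
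\end{proof}

\end{document}
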